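# On stability in energy space of sums of solitons of NLS in 1D with arbitrary speeds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sum of well separated ground states of a nonlinear Schrödinger equation (NLS) on the line, ordered by their speeds, is orbitally stable and locally asymptotically stable in $H^1$, however small the relative speeds are. Each ground state is subject to the usual spectral hypotheses and may carry an internal mode. We verify the hypotheses for the nonlinearity $|u|^{p-1}u$, for all $2<p<3+\sqrt3$ outside a discrete set.

## §1 Introduction

We study the NLS
$$iu_t+u_{xx}+g(u)=0,\qquad g(u)=f(|u|^2)u,\qquad u(0)=u_0\in H^1(\mathbb R),\tag{1.1}$$
near a sum of $K$ solitary waves with frequencies $\omega_1^0,\dots,\omega_K^0>0$ and speeds $v_1<\dots<v_K$. Our first hypotheses are the following.

**(H1)** $f=f_0+f_1$ is real valued, $f_0\in C^\infty([0,\infty))$, $f_0(0)=0$, and $f_1\in C^\infty((0,\infty))$. For some $p>2$ and all $k\ge0$, $|f_1^{(k)}(s)|\le C_ks^{(p-1)/2-k}$ on $(0,1]$.

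**(H2)** For $\omega$ near each $\omega_j^0$, the equation $\phi''-\omega\phi+g(\phi)=0$ has a smooth family of even positive solutions $\phi_\omega\in H^1$. The function $m(\omega)=\frac12\|\phi_\omega\|_{L^2}^2$ satisfies $m'(\omega_j^0)>0$.

With $V_1=f(\phi_\omega^2)+f'(\phi_\omega^2)\phi_\omega^2$ and $V_2=f'(\phi_\omega^2)\phi_\omega^2$, the linearization at $\phi_\omega$ is
$$H_\omega=\begin{pmatrix}-\partial_x^2+\omega-V_1&-V_2\\ V_2&\partial_x^2-\omega+V_1\end{pmatrix}.$$
For each $\omega=\omega_j^0$ we require:

**(H3)** $H_\omega$ has no eigenvalue in $(\omega,\infty)$, and $H_\omega U=\omega U$ has no bounded solution $U\neq0$.

**(H4)** $H_\omega$ has at most one eigenvalue $\lambda$ in $(0,\omega)$. If there is one, its eigenspace is spanned by an even function, and $(N-1)\lambda<\omega<N\lambda$ for an integer $2\le N<p$.

**(H5)** If $\lambda$ exists, it satisfies the Fermi Golden Rule, stated as Hypothesis 2.2 below.

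The integer $N$ may depend on $j$. For smooth $f$ the restriction $N<p$ is void. None of the hypotheses relates two different solitons. Set $\mathcal S_j(\gamma,y)=e^{i\gamma+iv_j(x-y)/2}\phi_{\omega_j^0}(x-y)$.

**Theorem 1.1.** *Assume (H1)–(H5) and let $v_1<\dots<v_K$ be arbitrary. There are $\delta_0,L_0,c,C>0$ with the following property. Suppose that $\delta\le\delta_0$, $L\ge L_0$, $y_{j+1}^0-y_j^0\ge L$, and*
$$\Big\|u_0-\sum_j\mathcal S_j(\gamma_j^0,y_j^0)\Big\|_{H^1}\le\delta .$$
*Then $u$ exists for all $t\ge0$, and there are $C^1$ functions $\gamma_j,y_j$ such that for all $t\ge0$*
$$\Big\|u(t)-\sum_j\mathcal S_j(\gamma_j(t),y_j(t))\Big\|_{H^1}+\sum_j|\dot y_j(t)-v_j|\le C(\delta+e^{-cL}).\tag{1.2}$$
*Moreover there are $\omega_j^+,v_j^+$ with $|\omega_j^+-\omega_j^0|+|v_j^+-v_j|\le C(\delta+e^{-cL})$ such that, as $t\to+\infty$, we have $\dot y_j\to v_j^+$ and*
$$e^{-i\gamma_j(t)}u(t,x+y_j(t))\to e^{iv_j^+x/2}\phi_{\omega_j^+}(x)\quad\text{locally uniformly in }x.\tag{1.3}$$

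**Proposition 1.2.** *There is a discrete subset $\mathcal P\ni3$ of $(2,3+\sqrt3)$ such that, for all other $p$ in this interval, $g(u)=|u|^{p-1}u$ satisfies (H1)–(H5) at every frequency.*

For these powers, then, Theorem 1.1 holds unconditionally, for any number of solitons, any frequencies and any distinct speeds. Since there are solitons of arbitrarily small $H^1$ norm, one cannot expect to replace (1.3) by scattering.

Solutions converging to a sum of solitons with distinct speeds were constructed by Martel and Merle [MM]. The result closest to ours is that of Martel, Merle and Tsai [MMT]. They prove orbital stability in $H^1$ without (H3)–(H5), but under two other restrictions. The nonlinearity must be flat at $0$, which excludes the subcritical powers, and the relative speeds must be large:
$$(v_{j+1}-v_j)^2>4|\omega_{j+1}^0-\omega_j^0|.\tag{1.4}$$

Asymptotic stability of sums was proved by Perelman [P1] for two fast solitons in 1D, and by Perelman [P3] and Rodnianski, Schlag and Soffer [RSS] in higher dimensions. Chen and Moutinho [ChM1] treat supercritical powers in 1D on a manifold of finite codimension, and in [ChM2] they develop the linear dispersive theory for general 1D charge transfer models. These nonlinear results rest on decay estimates, and need localized data and sufficiently high powers. For the integrable cubic equation see [KT]. For a single soliton in 1D, local asymptotic stability in $H^1$ is proved in [Ma1] without internal modes, and in [Ma2, CM2, R] with one internal mode. We know of no published result in the energy space for a non-integrable equation (1.1) when (1.4) fails.

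The role of (1.4) is to make a transfer of mass between solitons energetically unfavourable. Without it, we have to show that the dynamics does not perform such a transfer. In 1D distance does not help, because radiation bounces between the solitons without spreading.

Our main step is a balance law. If $M_j$ is the mass of the $j$-th soliton and $I_j\ge0$ is the energy of its internal mode, then $M_j-I_j/(N_j\lambda_j)$ is almost conserved. The reason is that, for each sign of the time frequency, one component of the linearized system is elliptic and carries no flux. A linear relative of this fact is the observation of Buslaev and Perelman [BP] that the difference of the two continuous spectral projections of $H_\omega$ is $\sigma_3$ up to a localized operator. The balance law and conservation of mass bound the radiation in $L^2$. A virial inequality with an asymmetric weight then gives one-sided bounds on the momenta, and conservation of energy closes the estimate.

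We borrow several tools. The refined profile is due to Cuccagna and Maeda [CM1, CM2]. The virial computation with exponential weights comes from Kowalczyk, Martel and Muñoz [KMM] and Martel [Ma1]. Pairing it with a Kato smoothing estimate is an idea of [CM2], after Mizumachi [Mi]. Our smoothing estimate contains the data at both ends of the time interval, like the two-point estimates of [MST]. Lemma 4.6 and the summation by parts in §4.3 follow [MMT].

We write $\|\cdot\|$ for the $L^2$ norm, $\langle u,w\rangle=\operatorname{Re}\int u\bar w\,dx$, $\langle x\rangle=(1+x^2)^{1/2}$, $\sigma_3=\operatorname{diag}(1,-1)$ and $F(s)=\int_0^sf$. The conserved quantities are
$$M(u)=\tfrac12\|u\|^2,\qquad P(u)=\tfrac12\operatorname{Im}\int\bar uu_x,\qquad E(u)=\tfrac12\|u_x\|^2-\tfrac12\int F(|u|^2),$$
and (1.1) reads $iu_t=\nabla E(u)$. Derivatives $D^ng$ are taken in the real sense.

## §2 Linearization, refined profile and modulation

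We fix $j$, omit it from the notation, and take $\omega$ near $\omega^0$. If there is no internal mode, everything which refers to $\xi$ or $z$ is to be deleted. In that case $\psi=\phi_\omega$ and $R=G_1=G_2=I=0$ below, and we put $N=2$, $\nu=1$. In all cases $g\in C^N$.

Call a function *localized* if it is even in $x$, smooth in $(\omega,x)$, and exponentially decaying with its derivatives. Differentiating $(\log\phi_\omega)'=-(\omega-F(\phi_\omega^2)/\phi_\omega^2)^{1/2}$ for $x\ge1$, we get $|\partial_\omega^k\partial_x^l\phi_\omega|\lesssim\langle x\rangle^k\phi_\omega$. So $\phi_\omega,V_1,V_2$ are localized, and the derivatives of $D^ng(\phi_\omega)$, $n\le N$, are polynomially bounded. In the gap $(-\omega,\omega)$, the resolvent and the reduced resolvents of $H_\omega$ preserve localized functions.

By (H2) and Weinstein [W1, W2],
$$Q_\omega(h):=\|h'\|^2+\omega\|h\|^2-\langle Dg(\phi_\omega)h,h\rangle\gtrsim\|h\|_{H^1}^2\tag{2.1}$$
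whenever $ih$ is orthogonal to $i\phi_\omega,\ \phi_\omega',\ ix\phi_\omega,\ \partial_\omega\phi_\omega$.

Let $\xi=(\xi_1,\xi_2)$ be a real eigenfunction for $\lambda$. Since $\sigma_3H_\omega$ is symmetric, $h=z\xi_1+\bar z\xi_2$ satisfies these orthogonality conditions. We have $Q_\omega(h)=\lambda|z|^2\int(\xi_1^2-\xi_2^2)$, so this integral is positive. Hence $\lambda$ is algebraically simple, and $\lambda,\xi$ continue smoothly in $\omega$.

Denote by $\mathbf t_\alpha$ the functions
$$i\phi_\omega,\quad\partial_\omega\phi_\omega,\quad\phi_\omega',\quad ix\phi_\omega,\quad\xi_1+\xi_2,\quad i(\xi_1-\xi_2).$$
The matrix $\langle i\mathbf t_\alpha,\mathbf t_\beta\rangle$ is invertible: it is block diagonal, with blocks proportional to $m'$, $m$ and $\int(\xi_1^2-\xi_2^2)$. The vectors $(\mathbf t_\alpha,\bar{\mathbf t}_\alpha)$ span an $H_\omega$-invariant space $\mathcal D$, on which the spectrum is $\{0,\pm\lambda\}$. At $\omega=\omega^0$, $\mathcal D$ contains every eigenfunction with eigenvalue in $[0,\omega)$.

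**Lemma 2.1.** *There are real localized $\phi_{mn}$, with $\phi_{00}=\phi_\omega$ and $(\phi_{10},\phi_{01})=\xi$, and real smooth $\lambda_n(\omega)$, with the following property. If*
$$\psi=\sum_{m+n\le N,\ m,n<N}z^m\bar z^n\phi_{mn},\qquad\Lambda=\lambda+\sum_{1\le n\le(N-1)/2}\lambda_n|z|^{2n},$$
*then*
$$R^0:=\psi''-\omega\psi+g(\psi)+\Lambda(z\partial_z-\bar z\partial_{\bar z})\psi=z^NG_1^0+\bar z^NG_2^0+r,$$
*where $G_1^0,G_2^0$ are real and localized and, for some $a>0$,*
$$|r|+|z|\,|\nabla_{x,\omega,z}r|\le o(|z|^N)e^{-4a|x|}.\tag{2.2}$$

*Proof.* Let $r_{mn}$ be the Taylor coefficient of $z^m\bar z^n$ in $R^0$. For $m\ge n$ and $2\le m+n\le N$,
$$(r_{mn},-r_{nm})=-(H_\omega-(m-n)\lambda)(\phi_{mn},\phi_{nm})+\delta_{m,n+1}\lambda_n\xi+k_{mn},$$
where $k_{mn}$ is real, localized and determined by the coefficients of lower degree. We make this vanish for $(m,n)\ne(N,0)$, by induction on $m+n$.

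If $2\le m-n\le N-1$, the operator is invertible by (H4). If $m-n=1$, we choose $\lambda_n$ so that $\lambda_n\xi+k_{mn}$ is in the range. If $m=n$, we invert $-\partial_x^2+\omega-V_1-V_2$ on even functions; its kernel is spanned by the odd function $\phi_\omega'$.

For (2.2), put $h=\psi-\phi_\omega$. Apart from polynomial terms of degree greater than $N$, $r$ equals $g(\phi_\omega+h)-\sum_{k\le N}D^kg(\phi_\omega)h^k/k!=o(|h|^N)$. A first derivative of this expression is
$$o(|h|^{N-1})(\partial\phi_\omega+\partial h)-D^{N+1}g(\phi_\omega)(\partial\phi_\omega,h^N)/N!,$$
and $D^{N+1}g(\phi_\omega)\partial\phi_\omega=O(\langle x\rangle)$. ∎

We fix $a$ so small that all the localized functions we use, with the derivatives and polynomial factors which occur, are $O(e^{-4a|x|})$. We put $\|h\|_a=\|e^{-a|x|}h\|$ and $\nu=N\lambda(\omega^0)$.

**Hypothesis 2.2.** *At $\omega=\omega^0$, the equation $(H_\omega-\nu)U=(G_1^0,-G_2^0)$ has no solution in $H^2$.*

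Integration by parts shows that this holds if
$$\Gamma:=\int(G_1^0\mathbf g_1+G_2^0\mathbf g_2)\,dx\ne0\tag{2.3}$$
for some bounded solution of $H_\omega\mathbf g=\nu\mathbf g$. This is the usual form of the rule.

Now let $q=(\gamma,y,b,\omega,z)$, $(\mathcal Th)(x)=e^{i\gamma+ib(x-y)}h(x-y)$ and $\Psi[q]=\mathcal T\psi$. Write $\partial_\alpha$ for derivatives in the real coordinates of $q$. The real vector field
$$X^0=(\omega+b^2)\partial_\gamma+2b\partial_y-i\Lambda(z\partial_z-\bar z\partial_{\bar z})$$
satisfies $iX^0\Psi-\nabla E(\Psi)=\mathcal TR^0$. For small $z$ the matrix $\langle i\partial_\alpha\Psi,\partial_\beta\Psi\rangle$ is invertible. So there is a unique $C^1$ field $X=X^0+O(|z|^N)$ such that
$$\mathcal R:=iX\Psi-\nabla E(\Psi)\quad\text{satisfies}\quad\langle\mathcal R,\partial_\alpha\Psi\rangle=0\ \text{ for all }\alpha.\tag{2.4}$$
We have $\mathcal R=\mathcal TR$, where $R=z^NG_1+\bar z^NG_2$ plus a remainder which obeys (2.2). The vector $\mathbf G=(G_1,-\bar G_2)$ differs from $(G_1^0,-G_2^0)$ by an element of $\mathcal D$. Since $H_\omega-\nu$ is invertible on $\mathcal D$, Hypothesis 2.2 also holds for $\mathbf G$.

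Define $\mathbf e$ by $\mathbf e(m(\omega))=E(\phi_\omega)$, so that $\mathbf e'(m(\omega))=-\omega$. Write $M=M(\Psi)$ and $P=P(\Psi)$. Then $M=m(\omega)+O(|z|^2)$, and $P=bM$ because $\psi$ is even. We define the internal energy $I$ by
$$E(\Psi)=\mathbf e(M)+P^2/M+I.\tag{2.5}$$
Expanding $E+\omega M$ at $\phi_\omega$ gives
$$I=\tfrac12Q_\omega(z\xi_1+\bar z\xi_2)+o(|z|^2)\approx|z|^2.\tag{2.6}$$

Suppose that $u$ solves (1.1), that $q(t)$ is $C^1$, and that $w=u-\Psi[q]$ satisfies
$$\langle iw,\partial_\alpha\Psi\rangle=0\quad\text{for all }\alpha.\tag{2.7}$$
Put $\mathbf n=\dot q-X(q)$, regarded as a derivation in $q$, and $\mathcal N=g(\Psi+w)-g(\Psi)-Dg(\Psi)w$. Then
$$iw_t=\nabla^2E(\Psi)w-\mathcal N-\mathcal R-i\mathbf n\Psi.\tag{2.8}$$
By (2.4), $\nabla^2E(\Psi)\partial_\alpha\Psi=iX\partial_\alpha\Psi+i(\partial_\alpha X)\Psi-\partial_\alpha\mathcal R$. Differentiating (2.7) in time, we therefore get
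$$\langle i\mathbf n\Psi,\partial_\alpha\Psi\rangle=-\langle w,\partial_\alpha\mathcal R\rangle-\langle\mathcal N,\partial_\alpha\Psi\rangle+\langle iw,\mathbf n\partial_\alpha\Psi\rangle.\tag{2.9}$$
Finally, (2.4) and the invariance of $E$ under phase rotations and translations give
$$\dot M=\langle i\mathbf n\Psi,\partial_\gamma\Psi\rangle,\qquad\dot P=-\langle i\mathbf n\Psi,\partial_y\Psi\rangle,\qquad\frac d{dt}E(\Psi)=-\langle i\mathbf n\Psi,X\Psi\rangle.\tag{2.10}$$

## §3 Two spacetime estimates for the linearized system

In this section all coefficients are taken at $\omega=\omega^0$. Let $W\in C([0,T],H^1)$ and $Z\in C^1([0,T],\mathbb C)$ solve
$$iW_t+W_{xx}-\omega W+V_1W+V_2\bar W+ZG_1+\bar ZG_2=\mathcal E,\qquad i\dot Z-\nu Z=\mathcal E',\tag{3.1}$$
with $Z=0$ if there is no internal mode. Fix a large $A_0\ge2/a$. For $A\ge A_0$ set
$$\rho=\|W\|_a+|Z|,\qquad\kappa_A=\rho+\|(e^{-|x|/A}W)_x\|.$$
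Since $e^{-|x|/A}|W(x)|\lesssim\langle x\rangle^{1/2}\kappa_A$, we have
$$\|e^{-3|x|/(2A)}\langle x\rangle W\|+\|e^{-3|x|/(2A)}W_x\|\le C_A\kappa_A.\tag{3.2}$$
We measure the errors by
$$\beta_A=\|e^{-2|x|/A}\mathcal E\|+|\mathcal E'|+\sum_\alpha|\langle iW,\mathbf t_\alpha\rangle|,\qquad\mathcal B_A=\kappa_A(0)^2+\kappa_A(T)^2+\int_0^T\beta_A^2\,dt.$$

**Lemma 3.1 (smoothing).** *For every $\vartheta>0$ there are $A\ge A_0$ and $C_\vartheta$, independent of $T$, such that*
$$\int_0^T\rho^2dt\le\vartheta\int_0^T\kappa_A^2\,dt+C_\vartheta\mathcal B_A.$$

**Lemma 3.2 (absence of flux).** *For all $A\ge A_0$, with $C$ independent of $A$ and both constants independent of $T$,*
$$\Big|\int_0^T\operatorname{Im}\int(V_2W^2+2ZW\bar G_2)\,dx\,dt\Big|\le\frac CA\int_0^T\rho^2dt+C_A\mathcal B_A.$$

The proofs are in §5.

## §4 Proof of Theorem 1.1

For each $j$ separately, the implicit function theorem gives $C^1$ parameters $q_j(t)$ such that $\Psi_j=\Psi[q_j]$ and $w_j=u-\Psi_j$ satisfy (2.7). This works as long as $u$ stays close to a well separated sum. Put
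$$\eta=u-\sum_k\Psi_k,\qquad w_j=\eta+\sum_{k\ne j}\Psi_k=\mathcal T_jW_j,\qquad Z_j=z_j^{N_j}.$$
Notice that $W_j$ contains the other solitons. We write $\Delta h=h(t)-h(0)$ and
$$D(t)=\|\eta\|_{H^1}^2+\sum_j\big(|z_j|^2+|\Delta M_j|+|\Delta P_j|\big).$$
For small $c$, the initial parameters are within $O(\delta+e^{-cL})$ of $(\gamma_j^0,y_j^0,v_j/2,\omega_j^0,0)$, and $D(0)\lesssim(\delta+e^{-cL})^2$. We prove the following more precise statement.

**Theorem 4.1.** *Under the assumptions of Theorem 1.1 the decomposition exists for all $t\ge0$, and*
$$\sup_{t\ge0}D(t)+\sum_j\int_0^\infty\big(|Z_j|^2+\|W_j\|_a^2+\|\partial_xW_j\|_a^2+|\dot M_j|+|\dot P_j|\big)dt\lesssim(\delta+e^{-cL})^2.$$

The bound on $D$ follows by continuity from the next lemma.

**Lemma 4.2.** *There are $C_0\ge1$ and $c,\epsilon_0>0$ with the following property. Suppose that $\epsilon:=C_0(\delta+e^{-cL})\le\epsilon_0$, and that on $[0,T]$*
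$$D\le\epsilon^2,\qquad y_{j+1}-y_j\ge L/2.\tag{4.1}$$
*Then $D\le\epsilon^2/2$ and $y_{j+1}-y_j\ge L-2+\frac12(v_{j+1}-v_j)t$ on $[0,T]$.*

We assume (4.1) from now on. It implies $|\omega_j-\omega_j^0|+|b_j-v_j/2|\lesssim\epsilon$. The proof uses finitely many weight scales and a time length $\tau$. These are fixed first, then $C_0$ and $c$, and last $\epsilon_0$. Constants without subscripts do not depend on these choices or on $T$. We write $o(1)$ for quantities which tend to $0$ with $\epsilon$, uniformly in $T$, once the other choices are made. In particular $1/L=o(1)$.

### §4.1 Equations near one soliton

We drop the index $j$ and use the notation of §3.

**Lemma 4.3.** *We have $|\mathbf n|\lesssim\epsilon\rho$ and*
$$|\dot b|+|\dot y-2b|+|\dot\gamma-\omega-b^2|\lesssim\rho,\qquad|\dot M|+|\dot P|+|\dot b|\lesssim\rho(\rho+\|W_x\|_a),\tag{4.2}$$
$$\frac d{dt}\Big(M-\frac I\nu\Big)=-\operatorname{Im}\int(V_2W^2+2ZW\bar G_2)\,dx+o(1)\rho^2.\tag{4.3}$$
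*For each fixed $A$, the pair $(W,Z)$ solves (3.1) with $\beta_A\le o(1)\kappa_A$.*

*Proof.* The function $W$ is bounded, $\rho\lesssim\epsilon$, and $e^{-s|x|}W=o(1)$ uniformly for each fixed $s>0$. Also $|\mathcal N|\lesssim|w|^2$ and $|\partial_\alpha\mathcal R|\lesssim|z|^{N-1}e^{-4a|x-y|}$. So (2.9) gives $|\mathbf n|\lesssim\epsilon\rho$, and the first part of (4.2) follows from $X=X^0+O(|Z|)$. The second part follows from (2.9), (2.10) and $b=P/M$, because $\partial_\gamma\mathcal R=i\mathcal R$ and $\langle w,\partial_y\mathcal R\rangle=\langle w_x,\mathcal R\rangle$.

The quadratic part of $\operatorname{Im}g(\phi_\omega+W)$ is $f'(\phi_\omega^2)\phi_\omega\operatorname{Im}W^2$. Hence
$$\dot M=-\operatorname{Im}\int\big(V_2W^2+W\bar Z\bar G_1+WZ\bar G_2\big)dx+o(1)\rho^2.$$
By (2.5) and (2.10), $\dot I=-\langle i\mathbf n\Psi,\Xi\Psi\rangle$, where
$$\Xi=X-2b\partial_y-(b^2-\mathbf e'(M))\partial_\gamma=-i\lambda(z\partial_z-\bar z\partial_{\bar z})+O(|z|^2).$$
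Thus (2.9) and (2.2) give
$$\dot I=\langle w,\Xi\mathcal R\rangle+O(\epsilon\rho^2)=-\nu\operatorname{Im}\int\big(W\bar Z\bar G_1-WZ\bar G_2\big)dx+o(1)\rho^2.$$
In $\dot M-\dot I/\nu$ the terms with $G_1$ cancel, and we get (4.3).

In the moving frame (2.8) becomes
$$iW_t+W_{xx}=(\dot\gamma-b\dot y+b^2)W+\dot b\,xW+i(\dot y-2b)W_x-g(\psi+W)+g(\psi)-R-\mathfrak m,\tag{4.4}$$
with $|\mathfrak m|\lesssim\epsilon\rho e^{-4a|x|}$. This is the first equation in (3.1), with
$$|\mathcal E|\lesssim o(1)\big(\langle x\rangle|W|+|W_x|+\rho e^{-a|x|}\big)+|W|^2.$$
From $\dot z=-i\Lambda z+O(\rho)$ we get $|\mathcal E'|\lesssim\epsilon\rho$. From (2.7) we get $|\langle iW,\mathbf t_\alpha\rangle|\lesssim\epsilon\rho$. Now use (3.2). ∎

In particular $\dot y_j=v_j+O(\epsilon)$, which proves the separation claimed in Lemma 4.2. We call *interaction term* an integral containing two factors which decay exponentially away from two different centers $y_j,y_k$. We take $c$ so small, in terms of the largest weight scale, that each such term is $O(e^{-3c(L+t)})=o(\epsilon^2)e^{-3ct}$. By (2.7), each $\langle i\eta,\partial_\alpha\Psi_k\rangle$ is an interaction term. Therefore
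$$M(u)=\sum_kM_k+M(\eta)+o(\epsilon^2),\qquad P(u)=\sum_kP_k+P(\eta)+o(\epsilon^2).\tag{4.5}$$
Using also (2.4), (2.5) and $\langle\mathcal R_k,\eta\rangle=O(\epsilon^3)$, we get
$$E(u)=\sum_k\Big(\mathbf e_k(M_k)+\frac{P_k^2}{M_k}+I_k\Big)+\frac12\|\eta_x\|^2-\frac12\sum_k\langle Dg(\Psi_k)\eta,\eta\rangle+o(\epsilon^2).\tag{4.6}$$

### §4.2 Virial inequality and balance law

Let $A_\pm\ge A_0$ and $A=\max(A_+,A_-)$. Set $\zeta(x)=e^{-|x|/A_\pm}$ for $\pm x\ge0$, and $\chi(x)=\int_0^x\zeta^2$. Put $\chi_k=A_+/2$ for $k>j$ and $\chi_k=-A_-/2$ for $k<j$. These are the limits of $\chi$ at $\pm\infty$.

**Lemma 4.4.** *For $W=W_j$ and $t\le T$,*
$$\frac12\int_0^t\|(\zeta W)_x\|^2\le C\int_0^t\rho^2+\sum_{k\ne j}\chi_k\big(\Delta P_k-b_j(t)\Delta M_k\big)+CA\big(\epsilon\|\eta(t)\|+D(0)\big)+o(\epsilon^2).$$

*Proof.* Put $h=\zeta W$, $\mathcal J=\frac12\int\chi\operatorname{Im}(\bar WW_x)$ and $\mathcal M=\frac12\int\chi|W|^2$. The function $\ell=g(\psi+W)-g(\psi)-g(W)+R+\mathfrak m$ satisfies $|\ell|\lesssim e^{-4a|x|}(|W|+\rho)$. We have $\dot{\mathcal J}=\langle\chi W_x+\frac12\chi'W,iW_t\rangle$. Inserting (4.4) and integrating by parts gives
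$$\begin{aligned}\dot{\mathcal J}+\dot b\,\mathcal M={}&\|h_x\|^2-\tfrac12(A_+^{-1}+A_-^{-1})|W(t,0)|^2-\tfrac12(\dot y-2b)\operatorname{Im}\int\bar hh_x\\&+\tfrac12\int\zeta^2\big(F(|W|^2)-f(|W|^2)|W|^2\big)-\langle\chi W_x+\tfrac12\chi'W,\ell\rangle.\end{aligned}$$
For $H^1$ solutions this is justified by mollifying $w$, since $\chi\in W^{2,\infty}$.

Uniformly in $A_\pm$ we have $|\chi|\le|x|$, $\chi'\le1$ and $\|W_x\|_a\lesssim\rho+\|h_x\|$. Also $\|h\|=o(1)$. So the second, third and last terms on the right are $O(\rho(\rho+\|h_x\|))$.

The fourth term is $O(\int\zeta^2|W|^3)$. For it we use the inequality of [KMM],
$$\int\zeta^2|v|^3\le9A^2\|v\|_{L^\infty}\|(\zeta v)_x\|^2.$$
To check it, integrate $e^{x/A_+}|\zeta v|^3$ by parts on $x>0$. This gives
$$\int_0^\infty\zeta^2|v|^3\le3A_+\int_0^\infty\zeta|v|^2|(\zeta v)_x|.$$
Apply Cauchy–Schwarz, and argue in the same way on $x<0$. We take $v=\mathcal T_j^{-1}\eta$. The other solitons contribute interaction terms, so the fourth term is $o(1)\|h_x\|^2+o(\epsilon^2)e^{-3ct}$.

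As in (4.5),
$$\mathcal M=\sum_{k\ne j}\chi_kM_k+O(A\|\eta\|^2)+o(\epsilon^2),$$
$$\mathcal J=\sum_{k\ne j}\chi_k(P_k-b_jM_k)+O(A\|\eta\|\,\|\eta\|_{H^1})+o(\epsilon^2).$$
In particular $\Delta\mathcal M=o(1)$. By (4.2) we may then replace $\dot b\,\mathcal M$ by $\dot b\,\mathcal M(0)$, and we obtain
$$\frac d{dt}\big(\mathcal J+b\,\mathcal M(0)\big)\ge\tfrac12\|h_x\|^2-C\rho^2-o(\epsilon^2)e^{-3ct}.$$
We integrate, and use $\Delta(P_k-b_jM_k)+M_k(0)\Delta b_j=\Delta P_k-b_j(t)\Delta M_k$. ∎

**Lemma 4.5.** *For each $j$, each fixed $A\ge A_0$ and $t\le T$,*
$$\int_0^T\rho_j^2\le C\epsilon^2,\qquad\int_0^T\kappa_{j,A}^2\le C_A\epsilon^2,\tag{4.7}$$
$$\Big|\Delta M_j-\frac{\Delta I_j}{\nu_j}\Big|\le\frac{C\epsilon^2}A+C_A\big(D(0)+\kappa_{j,A}(t)^2\big)+o(\epsilon^2).\tag{4.8}$$

*Proof.* Lemma 4.4 with $A_\pm=A$ and (4.1) give
$$\int_0^T\kappa_A^2\le C\int_0^T\rho^2+C_A\epsilon^2,$$
with $C$ independent of $A$. By Lemma 4.3, $\mathcal B_A\le C_A\epsilon^2+o(1)\int_0^T\kappa_A^2$. We apply Lemma 3.1 with $\vartheta=1/(4C)$ and absorb. This gives the first bound in (4.7), and the second follows for every fixed $A$. For (4.8), integrate (4.3) and use Lemma 3.2 on $[0,t]$ together with (4.7). ∎

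### §4.3 Closing the estimates

Estimate (4.8) is useful only at times when $\kappa_{j,A}$ is small. The next lemma covers the intervals between such times.

**Lemma 4.6.** *Fix $\tau>0$. If $0\le s\le t\le\min(T,s+\tau)$, then $D(t)\le CD(s)+o(\epsilon^2)$, with $C$ independent of $\tau$.*

*Proof.* Choose smooth $\theta_j(x)$ with $\sum\theta_j^2=1$, $\theta_j=1$ for $|x-y_j(s)|\le L/8$, and $|\theta_j^{(k)}|\lesssim L^{-k}$. During $[s,t]$ the centers move by less than $L/16$. The local conservation laws then show that
$$\widetilde M_j=\tfrac12\int\theta_j^2|u|^2,\qquad\widetilde P_j=\tfrac12\int\theta_j^2\operatorname{Im}(\bar uu_x)$$
vary by $O(\tau\epsilon^2/L)=o(\epsilon^2)$. As in (4.5),
$$\widetilde M_j=M_j+M(\theta_j\eta)+o(\epsilon^2),\qquad\widetilde P_j=P_j+P(\theta_j\eta)+o(\epsilon^2).\tag{4.9}$$

Let $\eta_j(x)=e^{-i\gamma_j-iv_jx/2}(\theta_j\eta)(x+y_j)$ and $d_j(M,P)=\mathbf e_j(M)+\omega_j^0M+(P-v_jM/2)^2/M$. By (4.6) and (4.9),
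$$E(u)+\sum_j\Big[\Big(\omega_j^0+\frac{v_j^2}4\Big)\widetilde M_j-v_j\widetilde P_j\Big]=\sum_j\Big[d_j(M_j,P_j)+I_j+\frac12Q_{\omega_j^0}(\eta_j)\Big]+o(\epsilon^2).$$
The left side varies by $o(\epsilon^2)$. The term $d_j(M_j,P_j)$ varies by $O(\epsilon^3)$, since $\nabla d_j=O(\epsilon)$ and (4.1) holds. Each $\eta_j$ satisfies the orthogonality conditions of (2.1) up to $o(\epsilon)$. So (2.1) and (2.6) give
$$\|\eta(t)\|_{H^1}^2+\sum_j|z_j(t)|^2\le CD(s)+o(\epsilon^2).$$
By (4.9) the same bound holds for $|M_j(t)-M_j(s)|+|P_j(t)-P_j(s)|$. ∎

*Proof of Lemma 4.2.* Let $B\ge A_0$ be large, put $A=B^2$, and let $\tau<t\le T$. By (4.7) there is $s\in[t-\tau,t]$ with $\sum_j\kappa_{j,A}(s)^2\le C_A\epsilon^2/\tau$. Recall that $D(0)\lesssim\epsilon^2/C_0^2$. We take $\tau$ and $C_0$ large in terms of $B$. Then $D(0)\le\epsilon^2/B^2$, and (4.8) gives
$$|\Delta M_j-\Delta I_j/\nu_j|\lesssim\epsilon^2/B^2.\tag{4.10}$$
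Here and in the next three steps everything is evaluated at time $s$.

*Mass.* Sum (4.10) over $j$, and use (4.5) and conservation of $M(u)$. This gives $\sum I_j/\nu_j+\frac12\|\eta\|^2\lesssim\epsilon^2/B^2$. By (2.6) and (4.10),
$$\|\eta\|^2+\sum_j\big(|z_j|^2+|\Delta M_j|\big)\lesssim\epsilon^2/B^2.\tag{4.11}$$

*Momentum.* Put $\Pi_j=\sum_{k>j}\Delta P_k$. Conservation of $P(u)$, (4.5) and (4.11) give $|\Pi_0|\lesssim\epsilon^2/B$. For $1\le j<K$, use Lemma 4.4 with $A_+=B$ and $A_-=A_0$, and discard its nonnegative left side. By (4.1), (4.7) and (4.11) we get $0\le\frac B2\Pi_j+C\epsilon^2$. That is,
$$\Pi_j\ge-C\epsilon^2/B.\tag{4.12}$$

*Energy.* Conservation of $E(u)$, (4.6) and (4.11) give $\frac12\|\eta_x\|^2+\sum v_j\Delta P_j\le C\epsilon^2/B^2$. Summing by parts,
$$\frac12\|\eta_x\|^2+v_1\Pi_0+\sum_{j=1}^{K-1}(v_{j+1}-v_j)\Pi_j\le C\epsilon^2/B^2.$$
The coefficients $v_{j+1}-v_j$ are positive. So (4.12) yields $\|\eta_x\|^2+\sum|\Pi_j|\lesssim\epsilon^2/B$.

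We have shown that $D(s)\le C\epsilon^2/B$. If $t\le\tau$, the same bound holds with $s=0$. In both cases Lemma 4.6 gives $D(t)\le C\epsilon^2/B+o(\epsilon^2)$. This is at most $\epsilon^2/2$ if $B$ was chosen large and $\epsilon_0$ is small. ∎

*End of the proofs of Theorems 4.1 and 1.1.* By Lemma 4.2, (4.1) persists and $u$ stays bounded in $H^1$. So $u$ is global for positive times. The integral bounds in Theorem 4.1 follow from (4.7) and (4.2), and (1.2) follows from (4.1) and (4.2).

The functions $|Z_j|^2$ and $\|W_j\|_a^2$ are integrable in time. They have bounded derivatives, by (3.1) and (4.4), so they tend to $0$. Since $W_j$ is bounded in $H^1$, it tends to $0$ locally uniformly. The functions $M_j,P_j$ have finite variation, so $\omega_j$ and $b_j$ have limits $\omega_j^+$ and $v_j^+/2$. Then $\dot y_j\to v_j^+$ by (4.2). Finally (1.3) follows from $e^{-i\gamma_j}u(t,x+y_j)=e^{ib_jx}(\psi_j+W_j)$. ∎

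## §5 Proofs of Lemmas 3.1 and 3.2

Extend $(W,Z)$ by $e^t(W(0),Z(0))$ for $t<0$, and by $e^{T-t}(W(T),Z(T))$ for $t>T$. Let $U=(U_1,U_2)$ and $(Y,\widetilde Y)$ be the unitary Fourier transforms in time, with kernel $e^{i\mu t}$, of $(W,\bar W)$ and $(Z,\bar Z)$. Then $U_2(\mu)=\overline{U_1(-\mu)}$ and $\widetilde Y(\mu)=\overline{Y(-\mu)}$, so it is enough to consider $\mu>0$.

The squared $L^2(\mathbb R)$ norms of $(\mu-\nu)Y$ and $(\mu+\nu)\widetilde Y$ are $O(\mathcal B_A)$. In particular
$$\int_{-\infty}^0|Y|^2d\mu=\int_0^\infty|\widetilde Y|^2d\mu\lesssim\mathcal B_A.\tag{5.1}$$
We treat the terms with $\widetilde Y$ as errors. For $\mu>0$, (3.1) becomes
$$(H_\omega-\mu)U=Y\mathbf G+e_0+\partial_xe_1,\qquad(\mu-\nu)Y=e_2,\qquad\int(U_1\bar{\mathbf t}_\alpha-U_2\mathbf t_\alpha)=e_{3,\alpha}.\tag{5.2}$$
The term $e_1$ comes from $W_{xx}$ outside $[0,T]$. Put
$$|e|_A=\|e^{-2|x|/A}e_0\|+\|e^{-2|x|/A}e_1\|+|e_2|+|e_3|,\qquad\mathbf r=\|U\|_a+|Y|.$$
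By (3.2), (5.1) and Plancherel's identity,
$$\int_0^\infty|e|_A^2\,d\mu\le C_A\mathcal B_A.\tag{5.3}$$

*Proof of Lemma 3.1.* By Plancherel, (5.1) and (5.3), it suffices to find, for each $\vartheta>0$, an $A$ such that all solutions of (5.2) with $\mu\ge0$ and $U\in H^1$ satisfy
$$\mathbf r\le\vartheta\|(e^{-|x|/A}U)'\|+A|e|_A.$$
Suppose this fails for every large $A=n$. Normalize the counterexamples $(\mu_n,U_n,Y_n)$ by $\mathbf r=1$. Then $\|(e^{-|x|/n}U_n)'\|\le1/\vartheta$, and the errors tend to $0$ locally. Also $|U_n|\le C_\vartheta\langle x\rangle^{1/2}e^{|x|/n}$.

Along a subsequence, $Y_n\to Y$, and $U_n\to U$ locally uniformly and in $\|\cdot\|_a$. The limit satisfies
$$U'\in L^2,\qquad\|U\|_a+|Y|=1.$$
If $\mu_n\to\infty$, dividing (5.2) by $\mu_n$ gives $U=0$ and $Y=0$, which is impossible. So we may assume $\mu_n\to\mu$, and $(U,Y)$ solves (5.2) without errors.

The functions $-U_1''+(\omega-\mu)U_1$ and $-U_2''+(\omega+\mu)U_2$ decay exponentially. Near $\pm\infty$, each component is therefore an exponentially decaying function plus a solution of the corresponding free equation. Since $U'\in L^2$, we get $U\in H^2$ if $\mu\ne\omega$, and $U\in L^\infty$ if $\mu=\omega$.

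If $Y\ne0$, then $\mu=\nu>\omega$, which contradicts Hypothesis 2.2. So $Y=0$. If $\mu\ge\omega$, then $U=0$ by (H3). If $\mu<\omega$, then $U\in\mathcal D$, and the last condition in (5.2) gives $U=0$. This contradicts the normalization. ∎

*Proof of Lemma 3.2.* For $\mu>0$ the second component of (5.2) is the elliptic equation
$$(-\partial_x^2+\omega+\mu-V_1)U_2=V_2U_1+Y\bar G_2-(e_0+\partial_xe_1)_2.$$
Multiply it by $\theta\bar U_2$, where $\theta=e^{-4|x|/A}$, and integrate. Let $\mathbf s^2=\int\theta(|U_2'|^2+|U_2|^2)$. The real part gives
$$\mathbf s^2\lesssim A^{-1}\mathbf s^2+\mathbf r^2+|e|_A\mathbf s.$$
Since $A_0$ is large, $\mathbf s\lesssim\mathbf r+|e|_A$. The imaginary part gives
$$\Big|\operatorname{Im}\int\theta(V_2U_1+Y\bar G_2)\bar U_2\Big|\lesssim A^{-1}\mathbf s^2+|e|_A\mathbf s.$$
Since $0\le1-\theta\le4|x|/A$, we conclude that
$$\Big|\operatorname{Im}\int(V_2U_1+Y\bar G_2)\bar U_2\,dx\Big|\lesssim A^{-1}\mathbf r^2+A|e|_A^2.\tag{5.4}$$

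The product $U_1\bar U_2=U_1(\mu)U_1(-\mu)$ is even in $\mu$. So Plancherel's identity gives
$$\iint_{\mathbb R^2}(V_2W^2+2ZW\bar G_2)=2\int_0^\infty\!\!\int(V_2U_1+Y\bar G_2)\bar U_2\,dx\,d\mu+2\int_{-\infty}^0\!\int Y\bar G_2\bar U_2\,dx\,d\mu.$$
We bound the imaginary part of the first term by (5.3) and (5.4). By (5.1) and Cauchy–Schwarz, the second term is $O(A^{-1}\int_{\mathbb R}\rho^2+A\mathcal B_A)$. The times outside $[0,T]$ contribute $O(\mathcal B_A)$. ∎

## §6 Proof of Proposition 1.2

For $2<p<5$, (H1) and (H2) are classical. By scaling we take $\omega=1$. Put $k=(p-1)/2\in(\frac12,2)$ and $\varrho=\operatorname{sech}^2(kx)$, and assume $k\ne1$. Then $V_1=(k+1)^2\varrho$ and $V_2=k(k+1)\varrho$.

**Lemma 6.1.** *$H_1$ has no eigenvalue $\mu>1$.*

*Proof.* We recall the argument of Perelman [P2] and Krieger and Schlag [KS], which works for every $k>0$. In the variable $s=\tanh(kx)$ the eigenvalue equation is
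$$-k^2\big((1-s^2)\partial_s\big)^2U+(1-\mu\sigma_3)U=(1-s^2)\mathbf VU,\qquad\mathbf V=(k+1)\begin{pmatrix}k+1&k\\k&k+1\end{pmatrix}.$$
Its singular points are $\pm1$ and $\infty$, and all are regular. At $\pm1$ the exponents are $\pm i\sqrt{\mu-1}/(2k)$ and $\pm\alpha$, where $\alpha=\sqrt{1+\mu}/(2k)$.

For an $L^2$ eigenfunction, $(1-s^2)^{-\alpha}U$ is therefore holomorphic at both points, with values there proportional to $(0,1)$. It is then entire and of polynomial growth, so it is a polynomial, of degree $n$ say. Its leading coefficient is an eigenvector of $\mathbf V$ with eigenvalue $k^2d(d+1)$, where $d=n+2\alpha$.

The eigenvalues of $\mathbf V$ are $k+1$ and $(k+1)(2k+1)$. So $d=1/k$ or $d=1+1/k$. Since $2\alpha>1/k$, this forces $n=0$. But $(0,1)$ is not an eigenvector of $\mathbf V$. ∎

**Lemma 6.2.** *$H_1$ has exactly one eigenvalue $\lambda$ in $(0,1)$. Its eigenspace is spanned by an even function, and $\lambda^2\ge(p-1)(5-p)/4$. The equation $H_1U=U$ has no bounded solution $U\ne0$.*

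*Proof.* We use the factorization of [CGNT, §3], where eigenvalue bounds of this kind are obtained. Let $L_\pm=-\partial_x^2+1-V_1\mp V_2$, $S=\partial_x+\tanh(kx)$, and
$$\mathcal L_1=-\partial_x^2+1+(k-1)\varrho,\qquad\mathcal L_2=-\partial_x^2+1-(k-1)(2k-1)\varrho.$$
Then $L_-=S^*S$, $\mathcal L_1=SS^*$ and $SL_+S^*=S^*\mathcal L_2S$. Hence $S^2L_+L_-=\mathcal L_1\mathcal L_2S^2$.

Let $H_1U=\mu U$ with $\mu>0$, and put $U_\pm=U_1\pm U_2$. Then $L_\pm U_\pm=\mu U_\mp$. The functions $h_2=S^2U_-$ and $h_1=\mu^{-1}\mathcal L_2h_2$ solve
$$\mathcal L_1h_1=\mu h_2,\qquad\mathcal L_2h_2=\mu h_1.\tag{6.1}$$
The map $U\mapsto h$ preserves parity. It is injective, because $\ker S^2=\operatorname{span}\{\phi_1,x\phi_1\}$ is annihilated by $L_+L_-$. Conversely, a nonzero $L^2$ solution of (6.1) yields an eigenfunction of $H_1$ with $U_+=(S^*)^2h_1\ne0$.

Let $l=|k-1|$. One of $\mathcal L_1,\mathcal L_2$, which we call $\mathcal L_r$, equals $-\partial_x^2+1$ plus a positive potential. The other is $\mathcal L_a=-\partial_x^2+1-l(l+k)\varrho$. Its ground state is $\operatorname{sech}^{l/k}(kx)$, with eigenvalue $1-l^2>0$.

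The function $\tanh(kx)$ is annihilated by $-\partial_x^2-2k^2\varrho$ and vanishes only at $0$. Since $l(l+k)<2k^2$, it follows that
$$\int|h'|^2-l(l+k)\int\varrho|h|^2>0\quad\text{if }h\in L^\infty,\ h'\in L^2,\ h(0)=0,\ h\ne0.\tag{6.2}$$

If (6.1) has a nonzero $L^2$ solution, then $\mu^2$ is an eigenvalue of $\mathcal L_a^{1/2}\mathcal L_r\mathcal L_a^{1/2}\ge\mathcal L_a$. By (6.2) and the min-max principle, this operator has at most one eigenvalue below $1$, counted with multiplicity, and none on odd functions. Moreover $\mu^2\ge1-l^2=(p-1)(5-p)/4$.

For existence, consider the self-adjoint operator
$$\mathbf L_\mu=\begin{pmatrix}\mathcal L_1&-\mu\\-\mu&\mathcal L_2\end{pmatrix},$$
whose essential spectrum is $[1-\mu,\infty)$. It is strictly positive for $\mu=0$. For $\mu=1$ its quadratic form is
$$\mathbf q(h)=\langle(\mathcal L_1-1)h_1,h_1\rangle+\langle(\mathcal L_2-1)h_2,h_2\rangle+\|h_1-h_2\|^2.$$
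On $h_1=h_2$ this is the form of $2(-\partial_x^2-l^2\varrho)$, which takes a negative value. So the bottom of the spectrum of $\mathbf L_\mu$ vanishes at some $\mu\in(0,1)$, where it is an eigenvalue.

Finally, suppose $H_1U=U$ with $U\ne0$ real and bounded. The derivatives of $U$ decay exponentially. So the corresponding $h\ne0$ belongs to the space $\{h\in L^\infty:h'\in L^2,\ h_1-h_2\in L^2\}$, and lies in the kernel of the form $\mathbf q$ there. Together with a negative direction it spans a plane on which $\mathbf q\le0$. But by (6.2), $\mathbf q$ is positive definite on the hyperplane $h_a(0)=0$. This is a contradiction. ∎

Thus (H3) holds. If $2<p<3+\sqrt3$ and $p\ne3$, then $\lambda>1/2$, and (H4) holds with $N=2$.

It remains to check (H5). With $\xi_\pm=\xi_1\pm\xi_2$ and $\mathbf g_\pm=\mathbf g_1\pm\mathbf g_2$, the constant (2.3) is
$$\Gamma(p)=\frac{p-1}8\int\phi_1^{p-2}\big[(p\xi_+^2-\xi_-^2)\mathbf g_++2\xi_+\xi_-\mathbf g_-\big]dx.$$
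Cuccagna and Maeda prove that $\Gamma(p)\ne0$ for $0<|p-3|\ll1$, for an even bounded solution $\mathbf g$ of $H_1\mathbf g=2\lambda\mathbf g$. See [CM2], and [CM3] for the details of the computation. As suggested in [CM2], we extend this by analyticity.

On each of the intervals $(2,3)$ and $(3,3+\sqrt3)$, the simple eigenvalue $\lambda$ is analytic in $p$. So is $\xi$, locally with values in an exponentially weighted space. Let $J$ be the solution of $H_1J=2\lambda J$ with $J\sim e^{-\sqrt{1+2\lambda}\,x}(0,1)$ at $+\infty$. Its Volterra equation shows that it is analytic in $p$. We have $J'(0)\ne0$, since otherwise $J$ would be an even eigenfunction, contrary to Lemma 6.1.

A solution has no exponentially growing part at $+\infty$ exactly when its Wronskian with $J$ vanishes. So the even bounded solutions are the multiples of the one with
$$\mathbf g(0)=(J_2'(0),-J_1'(0)),\qquad\mathbf g'(0)=0.$$
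This solution is analytic in $p$. For complex $p$ close to a given real value, it grows at an arbitrarily small exponential rate. Hence $\Gamma$ is analytic on both intervals. It does not vanish in a punctured neighborhood of $3$, so its zeros together with $3$ form a discrete subset $\mathcal P$ of $(2,3+\sqrt3)$. This proves Proposition 1.2. ∎

## References

[BP] V. Buslaev, G. Perelman, *On the stability of solitary waves for nonlinear Schrödinger equations*, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).

[CGNT] S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, *Spectra of linearized operators for NLS solitary waves*, SIAM J. Math. Anal. 39 (2007/08).

[ChM1] G. Chen, A. Moutinho, *Asymptotic stability of multi-solitons for 1d supercritical NLS*, arXiv:2509.03637.

[ChM2] G. Chen, A. Moutinho, *Scattering theory and dispersive estimates for general 1d charge transfer models*, arXiv:2510.11807.

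[CM1] S. Cuccagna, M. Maeda, *Coordinates at small energy and refined profiles for the nonlinear Schrödinger equation*, Ann. PDE 7 (2021).

[CM2] S. Cuccagna, M. Maeda, *The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$*, arXiv:2404.14287.

[CM3] S. Cuccagna, M. Maeda, *A note on the Fermi Golden Rule constant for the pure power NLS*, arXiv:2405.01922.

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes*, J. Eur. Math. Soc. 24 (2022).

[KS] J. Krieger, W. Schlag, *Stable manifolds for all monic supercritical focusing nonlinear Schrödinger equations in one dimension*, J. Amer. Math. Soc. 19 (2006).

[KT] H. Koch, D. Tataru, *Multisolitons for the cubic NLS in 1-d and their stability*, Publ. Math. IHÉS 140 (2024).

[Ma1] Y. Martel, *Asymptotic stability of solitary waves for the 1D cubic-quintic Schrödinger equation with no internal mode*, arXiv:2110.01492.

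[Ma2] Y. Martel, *Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schrödinger equation*, Invent. Math. 237 (2024).

[Mi] T. Mizumachi, *Asymptotic stability of small solitary waves to 1D nonlinear Schrödinger equations with potential*, J. Math. Kyoto Univ. 48 (2008).

[MM] Y. Martel, F. Merle, *Multi solitary waves for nonlinear Schrödinger equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 23 (2006).

[MMT] Y. Martel, F. Merle, T.-P. Tsai, *Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schrödinger equations*, Duke Math. J. 133 (2006).

[MST] J. Metcalfe, J. Sterbenz, D. Tataru, *Local energy decay for scalar fields on time dependent non-trapping backgrounds*, Amer. J. Math. 142 (2020).

[P1] G. Perelman, *Some results on the scattering of weakly interacting solitons for nonlinear Schrödinger equations*, Math. Top. 14, Akademie Verlag (1997).

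[P2] G. Perelman, *On the formation of singularities in solutions of the critical nonlinear Schrödinger equation*, Ann. Henri Poincaré 2 (2001).

[P3] G. Perelman, *Asymptotic stability of multi-soliton solutions for nonlinear Schrödinger equations*, Comm. Partial Differential Equations 29 (2004).

[R] G. Rialland, *Asymptotic stability of solitons for near-cubic NLS equation with an internal mode*, arXiv:2404.13980.

[RSS] I. Rodnianski, W. Schlag, A. Soffer, *Asymptotic stability of N-soliton states of NLS*, arXiv:math/0309114.

[W1] M. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).

[W2] M. Weinstein, *Lyapunov stability of ground states of nonlinear dispersive evolution equations*, Comm. Pure Appl. Math. 39 (1986).
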